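\documentclass[a4paper,12pt]{scrartcl}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ci}{\mathrm{i}}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title{Polyhedra with Prescribed Edge Lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A triangulation of the sphere with $n$ vertices and generic edge lengths has finitely many complex realizations in three-dimensional space. We prove that their number is $2^{n-4}|P'(2)|$, where $P$ is the chromatic polynomial, and that it equals $2^{n-3}$ times the number of Schnyder woods. We give a combinatorial characterization of the edge lengths for which this number is attained. We also show that the realizations have distinct volumes. This determines the degree of the minimal Sabitov polynomial for every triangulated sphere.
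\end{abstract}

\section{Introduction}

Take a triangulation $G$ of the sphere with $n$ vertices and prescribe a length for each edge. We ask how many polyhedra, possibly self-intersecting, have these edge lengths. At most one of them is convex, up to congruence, by Cauchy's theorem. There are finitely many for almost all lengths~\cite{Gluck}, and infinitely many for some special ones~\cite{Bricard,Connelly}. As usual in rigidity theory, we count the complex solutions of the distance equations up to direct isometries. For generic lengths, the result is a number that depends only on~$G$.

The main result of this paper is that this number is
\[
	N(G)\;=\;2^{n-3}\,S(G)\;=\;2^{n-4}\,\bigl|P_G'(2)\bigr|\,,
\]
where $S(G)$ is the number of Schnyder woods of $G$ and $P_G$ is its chromatic polynomial. We also say exactly which lengths are exceptional. Provided that no face is degenerate, there are $N(G)$ isolated realizations, counted with multiplicity, if and only if no induced cycle has lengths adding up to zero for some choice of signs. Otherwise there are fewer.

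Our starting point is the work of Grasegger, Legersk\'y and Schicho~\cite{GLS} on flexible labelings in the plane. They follow a motion to infinity to obtain a two-coloring of the edges, and they recover a motion from such a coloring by turning one color class against the other. They ask what can be said about the edge lengths of flexible labelings. They also observe that in space every non-complete graph has a flexible labeling, so that the interest there lies in the lengths rather than in the graph. For polyhedra, Gallet and the same authors~\cite{GGLS} proved that a flex forces a cycle with signed length zero. Our result shows that these cycles describe precisely when realizations are lost at infinity.

In the plane, generic realizations can be counted by a recursion~\cite{Capco}. In space, one has computer calculations for small graphs~\cite{GKT} and bounds. For triangulations, Dewar, Nixon and Smith~\cite{DNS} proved the lower bound $2^{n-3}$ in our normalization. Bartzos, Emiris and Schicho~\cite{BES} obtained the upper bound $2^{n-3}S(G)$ as a multihomogeneous B\'ezout number, and their computations indicated that it is attained. We confirm this for all triangulations. The expression by the chromatic polynomial resembles the theorem of Greene and Zaslavsky~\cite{GZ} that $|P_G'(1)|$ counts bipolar orientations. We have not found it in the literature.

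The number $N(G)$ has a second meaning. Sabitov~\cite{Sabitov} proved that the volume of a polyhedron is a root of a monic polynomial whose coefficients are polynomials in the squared edge lengths. This extends Heron's formula and implies the bellows theorem. The least possible degree is $16$ for the octahedron~\cite{AS}, and Fedorchuk and Pak~\cite{FP} gave exponential bounds on the degrees of such relations; see also the survey~\cite{SabitovSurvey}. We prove that the least degree is always $N(G)$. In particular, a generic polyhedron is determined by its edge lengths together with its volume.

Section~\ref{sec:defs} contains the definitions. The characterization of the lengths with $N(G)$ realizations is proved in Section~\ref{sec:main}, and the chromatic formula in Section~\ref{sec:chromatic}. Section~\ref{sec:volume} treats the volume, and Section~\ref{sec:examples} evaluates the formula on some families.

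\section{Labelings of Triangulations and their Realizations}\label{sec:defs}

This section introduces labelings, realizations and the number $N(G)$. It ends with two known tools for induction on triangulations.

A \emph{triangulation} is a simple graph $G=(V_G,E_G)$ embedded in the sphere so that all faces are triangles. We write $n=|V_G|$, so $|E_G|=3n-6$, and we assume $n\ge4$ except as the base of an induction. One face $a_1a_2a_3$ is chosen as the \emph{outer face}. The other $n-3$ vertices and $3n-9$ edges are \emph{inner}.

For $p,q\in\CC^3$, let $p\cdot q$ be the standard bilinear form and $p^2=p\cdot p$. A \emph{placement} is a map $\rho\colon V_G\to\CC^3$, and we put $\ell_{uv}(\rho)=(\rho(u)-\rho(v))^2$. It does no harm to allow complex lengths.

\begin{defn}
	A \emph{labeling} of $G$ is a map $\lambda\colon E_G\to\CC$.
	\begin{enumerate}
		\item A \emph{realization} of $\lambda$ is a placement with $\ell_e(\rho)=\lambda(e)^2$ for all $e\in E_G$. Two realizations are \emph{equivalent} if they differ by a direct isometry, that is, by an element of $\mathrm{SO}_3(\CC)\ltimes\CC^3$.
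		\item A cycle $C$ is \emph{zero-sum} if $\sum_{e\in E_C}\pm\lambda(e)=0$ for some choice of signs.
		\item The labeling is \emph{nondegenerate} if no face is zero-sum.
	\end{enumerate}
\end{defn}

These notions depend only on $\lambda^2$. We say that a statement holds for \emph{generic} labelings if it holds whenever $\lambda^2$ is outside some proper algebraic subset of $\CC^{E_G}$.

By Heron's formula, a triangle in $\CC^3$ is not zero-sum if and only if two of its edge vectors have nonzero Gram determinant. We call such a triangle nondegenerate. The two edge vectors and their cross product then form a basis. Hence two nondegenerate triangles with the same side lengths differ by exactly one direct isometry. If the outer face is nondegenerate, we fix a triangle $A_1A_2A_3$ with its side lengths, and the equivalence classes of realizations correspond to the solutions of
\begin{equation}\label{eq:system}
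	\rho(a_i)=A_i\quad(i=1,2,3)\,,\qquad \ell_e(\rho)=\lambda(e)^2\quad\text{for all inner edges }e\,.
\end{equation}
These are $3n-9$ equations for the $3n-9$ coordinates of the inner vertices. Let $m(G,\lambda)$ be the number of isolated solutions, counted with multiplicity.

A solution is \emph{simple} if the Jacobian of~\eqref{eq:system} is invertible there. A vector annihilated by all the differentials $d\ell_e$ can be made to vanish on the outer face by subtracting a unique infinitesimal isometry. Therefore a solution is simple if and only if the $d\ell_e$, $e\in E_G$, are linearly independent at it.

We use the following observation several times.
\begin{itemize}
	\item[$(*)$] Let $B$ be a constructible set of placements that is closed under equivalence and has dimension less than $3n$. Then a generic labeling has no realization in $B$.
\end{itemize}
Indeed, equivalence classes with nondegenerate outer face have dimension six. So those in $B$ produce a set of squared lengths of dimension less than $3n-6$.

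\begin{defn}
	Let $S(G)$ be the number of orientations of the inner edges in which every inner vertex has outdegree three. We put $N(G)=2^{n-3}S(G)$.
\end{defn}

These orientations are in bijection with the Schnyder woods of $G$, and there is always at least one~\cite{Schnyder,FO}. We will see that $S(G)$ does not depend on the outer face.

An edge $e$ is \emph{contractible} if its endpoints have exactly two common neighbors, or equivalently if every triangle containing $e$ is a face. In this case, contracting $e$ and merging parallel edges gives a triangulation $G/e$.

\begin{lem}\label{lem:contractible}
	Let $y$ be a vertex of a triangle in $G$, and let $R$ be a side of this triangle whose interior contains a vertex. Then some contractible edge joins $y$ to a vertex in the interior of $R$. In particular, every vertex lies on a contractible edge.
\end{lem}
\begin{proof}
	Take a minimal region $R'\subseteq R$ that is bounded by a triangle through $y$ and has a vertex in its interior. Since $R'$ is not a face, $y$ has a neighbor $z$ in the interior of $R'$. A non-facial triangle containing $yz$ would bound a smaller region of the same kind. For the last claim, let $R$ be the complement of a face at $y$.
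\end{proof}

The next lemma is Whiteley's vertex splitting~\cite{Whiteley}, with some further functions carried along. Let $H$ be a graph with an edge $yz$ whose endpoints have exactly two common neighbors $y_1,y_2$. Let $H'$ be the simple graph obtained by merging $y$ into $z$. We identify placements of $H'$ with placements of $H$ such that $\rho(y)=\rho(z)$.

\begin{lem}\label{lem:split}
	Let $\varphi_1,\dots,\varphi_k$ be polynomial functions on placements of $H$, let $\varphi_i'$ be their restrictions to placements of $H'$, and let $T\subseteq(\CC^3)^{V_{H'}}$ be a linear subspace. Let $\rho$ be a placement of $H'$ such that $\rho(z),\rho(y_1),\rho(y_2)$ are not collinear. Assume that the forms $d\varphi_i'$ and $d\ell_e$, $e\in E_{H'}$, taken at $\rho$, are linearly independent on $T$. Then, for a suitable position of $y$, the forms $d\varphi_i$ and $d\ell_e$, $e\in E_H$, are linearly independent on $T\times\CC^3$.
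\end{lem}
\begin{proof}
	Choose $\delta$ so that $\delta$, $\rho(z)-\rho(y_1)$, $\rho(z)-\rho(y_2)$ is a basis, and place $y$ at $\rho(z)+t\delta$. Write $\dot\rho$ for a tangent vector and $\xi=\dot\rho(y)-\dot\rho(z)$. For $t\ne0$, we may replace $d\ell_{yz}$ by the proportional form $\delta\cdot\xi$. It then suffices to check independence at $t=0$. There, the three forms
	\[
		\delta\cdot\xi\,,\qquad d\ell_{yy_i}-d\ell_{zy_i}=2(\rho(z)-\rho(y_i))\cdot\xi\quad(i=1,2)
	\]
	are independent, and their common kernel is $\{\xi=0\}\cong T$. On this kernel, the remaining forms are those of $H'$.
\end{proof}

\section{Realizations and Zero-Sum Cycles}\label{sec:main}

Here we characterize the labelings with $N(G)$ realizations. Each implication rests on one lemma. The first lemma turns a solution at infinity into a zero-sum cycle. The second provides the two halves from which we build realizations that escape to infinity.

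We embed $\CC^3$ by $x\mapsto(x:x^2:1)$ into the smooth quadric
\[
	Q=\{(x:r:\tau)\in\PP^4 \colon x^2=r\tau\}\,.
\]
Points with $\tau\ne0$ are \emph{finite}, and we identify them with points of $\CC^3$. The other points are \emph{infinite}. The equation of an edge $uv$ extends to $Q\times Q$ as
\begin{equation}\label{eq:hom}
	r_u\tau_v+r_v\tau_u-2\,x_u\cdot x_v=\lambda(uv)^2\,\tau_u\tau_v\,.
\end{equation}
The compactification and the proof of the next lemma are taken from~\cite{GGLS}, where they are applied to a limit of a flex. The point for us is that the argument needs nothing but the equations~\eqref{eq:hom}.

\begin{lem}\label{lem:infinity}
	Let $\lambda$ be any labeling, and consider a map $V_G\to Q$ satisfying~\eqref{eq:hom} for all edges. Call a face finite if its three vertices are finite. If an edge $e$ lies in one finite face and one face that is not finite, then $e$ lies on a zero-sum cycle. Moreover, $G$ then has an induced zero-sum cycle.
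\end{lem}
\begin{proof}
	Call an edge or a face \emph{mixed} if it has both finite and infinite vertices. Let $uv$ be a mixed edge with $u$ finite and $v$ infinite. Then $x_v^2=0$, and \eqref{eq:hom} says that $u$ lies in
	\[
		\Pi_v=\{p\in\CC^3\colon 2\,p\cdot x_v=r_v\}\,.
	\]
	We have $x_v\neq0$, since otherwise $r_v=0$ as well. So $\Pi_v$ is a plane.

	Every mixed face has exactly two mixed edges, and every mixed edge lies in two mixed faces. Hence the mixed faces form cyclic strips. The plane is the same for all mixed edges of a strip. This is clear for two consecutive mixed edges that share their infinite vertex. Otherwise they are $uv$ and $uv'$, where $v$ and $v'$ are adjacent and infinite. Then \eqref{eq:hom} gives $x_v\cdot x_{v'}=0$, and orthogonal isotropic vectors in $\CC^3$ are proportional. Thus $\Pi_v$ and $\Pi_{v'}$ are parallel, and both contain $u$.

	The non-finite face at $e$ is mixed. Let $\Pi$ be the plane of its strip. The finite vertices along the strip form a closed walk in $\Pi$. This walk uses $e$ exactly once, because the other face at $e$ is not mixed. So $e$ lies on a cycle whose vertices are all in $\Pi$.

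	The bilinear form has rank one on the orthogonal complement of a nonzero isotropic vector. Hence there is an affine function $\eta$ on $\Pi$ such that $(p-q)^2=(\eta(p)-\eta(q))^2$ for all $p,q\in\Pi$. It follows that every cycle with vertices in $\Pi$ is zero-sum, and a shortest such cycle is induced.
\end{proof}

For the other implication we use the isotropic coordinates of~\cite{GLS}. A point $(p_1,p_2,p_3)$ is described by $W=p_1+\ci p_2$, $Z=p_1-\ci p_2$ and $h=p_3$, so that
\[
	\ell_{uv}=(W_u-W_v)(Z_u-Z_v)+(h_u-h_v)^2\,.
\]
An induced cycle that is not a face has vertices on both of its sides.

\begin{lem}\label{lem:disk}
	Let $C$ be an induced cycle that is not a face. Let $I$ be the set of vertices strictly on one side of $C$, and let $E_I$ be the set of edges meeting $I$. Let $T$ be the space of placements of $V_C\cup I$ with $Z_v=0$ for all $v\in V_C$. Then the map
	\[
		T\to\CC^{V_C}\times\CC^{E_I}\,,\qquad \rho\mapsto\bigl((h_v)_{v\in V_C},(\ell_e)_{e\in E_I}\bigr)
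	\]
	is dominant.
\end{lem}
\begin{proof}
	We show by induction on $|I|$ that the differential is surjective at some point. If $I=\{y\}$, then $\ell_{yv}=(W_y-W_v)Z_y+(h_y-h_v)^2$. For $Z_y\ne0$, it is enough to vary $h_v$ and $W_v$ for $v\in V_C$.

	Let $|I|\ge2$. Two vertices of $I$ are adjacent. Otherwise the neighbors of any $y\in I$ would form a cycle with vertices on $C$. This cycle would be $C$, because $C$ is induced, and so $I=\{y\}$. If an edge within $I$ is not contractible, then it lies in a non-facial triangle, and one side of this triangle is contained in the chosen side of $C$. Lemma~\ref{lem:contractible} then gives a contractible edge within $I$. So in any case there is a contractible edge $yz$ with $y,z\in I$.

	The cycle $C$ is still induced and non-facial in $G/yz$. We apply the induction hypothesis at a generic point, and then Lemma~\ref{lem:split} to the graph $(V_C\cup I,E_I)$, with the heights $h_v$, $v\in V_C$, as the additional functions.
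\end{proof}

\begin{thm}\label{thm:main}
	Let $\lambda$ be a nondegenerate labeling of a triangulation $G$. Then $m(G,\lambda)\le N(G)$, and equality holds if and only if $G$ has no induced zero-sum cycle. In the case of equality, all solutions of~\eqref{eq:system} are isolated.
\end{thm}
\begin{proof}
	$\impliedby$: Assume that no induced cycle is zero-sum. Place the outer vertices at $A_1,A_2,A_3$, and consider the equations~\eqref{eq:hom} of the inner edges on $Q^{n-3}$. The outer face is finite. If a solution had an infinite vertex, then some edge would separate a finite face from a non-finite one, contrary to Lemma~\ref{lem:infinity}. So the solution set is a projective variety contained in $(\CC^3)^{n-3}$. It is therefore finite, and as a scheme it is the solution set of~\eqref{eq:system}.

	Let $H_v$ be the hyperplane class of the factor of an inner vertex $v$, and put $H_v=0$ for outer vertices. The equation of $uv$ is a section of the line bundle of class $H_u+H_v$. If $d$ sections of line bundles on a smooth projective variety of dimension $d$ have finitely many common zeros, then their number, with multiplicities, is the intersection number of the classes~\cite[Section~14.1]{Fulton}. Hence
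	\[
		m(G,\lambda)=\int_{Q^{n-3}}\ \prod_{uv\text{ inner}}(H_u+H_v)\,.
	\]
	A term in the expansion selects one endpoint of every inner edge. It vanishes unless each inner vertex is selected exactly three times, and then it equals $2^{n-3}$, since $Q$ has degree two. This is the B\'ezout number of~\cite{BES}, and we obtain $m(G,\lambda)=2^{n-3}S(G)$.

	$\implies$: Let $C$ be an induced zero-sum cycle. We prove that $m(G,\lambda)<N(G)$, which also completes the proof of the inequality. The cycle is not a face. We color the vertices on its two sides red and blue, and we pick a red vertex $p$ and a blue vertex $q$.

	Consider a placement of $C$ and the red vertices with $Z_v=0$ on $C$, and a placement of $C$ and the blue vertices with $W_v=0$ on $C$. Assume that they have the same heights on $C$, and that $Z_p\ne0$ and $W_q\neq0$. For $v\in V_C$, we take $W_v$ from the red placement and $Z_v$ from the blue one. For $t\ne0$, we define a placement of $G$ in the coordinates $(W,Z,h)$ by
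	\begin{equation}\label{eq:grid}
		\rho_t(v)=\begin{cases}
			(W_v,\ Z_v,\ h_v)&\text{if $v$ is red},\\
			(W_v,\ tZ_v,\ h_v)&\text{if $v\in V_C$},\\
			(W_v/t,\ tZ_v,\ h_v)&\text{if $v$ is blue}.
		\end{cases}
	\end{equation}
	The squared length of an edge with two red or two blue endpoints does not depend on $t$. For an edge $uv$ with $v\in V_C$, the value of $\ell_{uv}(\rho_t)-(h_u-h_v)^2$ is
	\[
		(W_u-W_v)(Z_u-tZ_v)\,,\qquad t(W_u-W_v)(Z_u-Z_v)\,,\qquad (W_u-tW_v)(Z_u-Z_v)
	\]
	when $u$ is red, on $C$, or blue, respectively. So as $t\to0$, each edge with a colored endpoint tends to its squared length in the red or blue placement, and each edge $uv$ of $C$ tends to $(h_u-h_v)^2$. On the other hand,
	\[
		\ell_{pq}(\rho_t)=-W_qZ_p/t+O(1)\,.
	\]

	Since $C$ is zero-sum, there are heights with $(h_u-h_v)^2=\lambda(uv)^2$ for all edges $uv$ of $C$. Apply Lemma~\ref{lem:disk} to the red side and, with $W$ and $Z$ exchanged, to the blue side. It shows that pairs of placements as above attain a dense set of values for the heights on $C$ and the squared lengths of the edges not on $C$. Consequently, there is a sequence of placements $\rho^{(j)}$ with
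	\[
		\ell_e(\rho^{(j)})\to\lambda(e)^2\quad\text{for all }e\in E_G\,,\qquad |\ell_{pq}(\rho^{(j)})|\to\infty\,.
	\]
	The placements whose lengths have a zero-sum cycle form an algebraic set. It is a proper subset, by the first part and $S(G)\ge1$. After a perturbation, we may thus assume that the labeling $\lambda_j$ of $\rho^{(j)}$ has no zero-sum cycle.

	Choose the fixed triangles for the $\lambda_j$ so that they converge to $A_1A_2A_3$. Isolated solutions of a square system persist under small perturbations, with the same total multiplicity. Hence a fixed bounded set contains solutions for $\lambda_j$ of total multiplicity at least $m(G,\lambda)$, for all large $j$. The solution equivalent to $\rho^{(j)}$ eventually lies outside this set. Therefore $m(G,\lambda)+1\le m(G,\lambda_j)=N(G)$.
\end{proof}

\begin{cor}\label{cor:generic}
	A generic labeling has exactly $N(G)$ realizations up to equivalence, and all of them are simple.
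\end{cor}
\begin{proof}
	A generic labeling has no zero-sum cycle. By Sard's theorem, it is a regular value of the map $(\ell_e)_{e\in E_G}$.
\end{proof}

\begin{exmp}
	The octahedron has $S(G)=2$, and its non-facial induced cycles are its three equators. A nondegenerate labeling therefore has $16$ isolated realizations, with multiplicity, precisely when no equator is zero-sum.
\end{exmp}

\begin{exmp}
	Suppose that $W_v=Z_v=0$ for all $v\in V_C$ in~\eqref{eq:grid}. Then the edge lengths do not depend on $t$, and the blue side rotates about the line containing $C$. This is the kind of motion used in~\cite[Section~6]{GLS}. For general data, the lengths in~\eqref{eq:grid} only converge, and a realization is lost at infinity.
\end{exmp}

\section{Schnyder Woods and the Chromatic Polynomial}\label{sec:chromatic}

We now express $S(G)$ by the chromatic polynomial $P_G(q)$. The proof shows that both sides change in the same way when an edge is flipped.

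\begin{thm}\label{thm:chromatic}
	Every triangulation $G$ with $n\ge3$ vertices satisfies
	\[
		S(G)=\tfrac12(-1)^{n-1}P_G'(2)\,.
	\]
	Consequently, $N(G)=2^{n-4}|P_G'(2)|$ for every choice of the outer face.
\end{thm}
\begin{proof}
	For a loopless multigraph $H$, put $\sigma(H)=\frac12(-1)^{|V_H|-1}P_H'(2)$. We extend $S$ to multigraphs with three marked vertices $a_1,a_2,a_3$ as well. In the ring $\mathbb{Z}[x_v\colon v\in V_H]/(x_v^4\colon v\in V_H)$, let $[f]$ be the coefficient of $\prod_v x_v^3$ in $f$, and put
	\[
		S(H)=\Bigl[x_{a_1}^3x_{a_2}^2x_{a_3}\prod_{uv\in E_H}(x_u+x_v)\Bigr]\,.
	\]
	For a triangulation, the leading monomial times the factors of the three outer edges equals $x_{a_1}^3x_{a_2}^3x_{a_3}^3$. So this agrees with the earlier definition.

	Let $e=v_1v_3$ be an inner edge of $G$ with faces $v_1v_2v_3$ and $v_1v_3v_4$, and assume that $e^*=v_2v_4$ is not an edge. Replacing $e$ by $e^*$ gives a triangulation $G^*$ with the same outer face. In this proof, $G/e$ is the multigraph obtained by contracting $e$ and merging only the two pairs of parallel edges that come from its faces. We define $G^*/e^*$ likewise. The marked vertices stay distinct in both. We claim that
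	\begin{equation}\label{eq:flip}
		F(G)-F(G^*)=F(G/e)-F(G^*/e^*)\qquad\text{for }F=\sigma\text{ and for }F=S\,.
	\end{equation}
	For $\sigma$, this follows from $P_G+P_{G/e}=P_{G-e}=P_{G^*}+P_{G^*/e^*}$.

	For $S$, write $x_i=x_{v_i}$ and
	\[
		\alpha=x_1+x_3\,,\quad \mu=x_1x_3\,,\quad \beta=x_2+x_4\,,\quad \nu=x_2x_4\,.
	\]
	Let $f$ be the product of $x_{a_1}^3x_{a_2}^2x_{a_3}$ and the factors of all edges other than $e$ and the four sides of $v_1v_2v_3v_4$. These sides contribute
	\[
		\Omega=(x_2^2+\alpha x_2+\mu)(x_4^2+\alpha x_4+\mu)=(\mu-\nu)^2+(\alpha+\beta)(\alpha\nu+\beta\mu)\,,
	\]
	and $S(G)-S(G^*)=[f\,\Omega\,(\alpha-\beta)]$. Put $\Delta=x_1^3+x_1^2x_3+x_1x_3^2+x_3^3$. Multiplying by $\Delta$ and taking the top coefficient has the same effect as identifying $x_3$ with $x_1$ and taking the top coefficient in the remaining variables. Hence $S(G/e)=[f\Theta]$ with $\Theta=(x_1^2+\beta x_1+\nu)\Delta$. Since
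	\[
		\Delta=\alpha^3-2\alpha\mu\,,\qquad x_1\Delta=\mu(\alpha^2-\mu)\,,\qquad x_1^2\Delta=\alpha\mu^2\,,
	\]
	we get $\Theta=\alpha\mu^2+\beta\mu(\alpha^2-\mu)+\nu(\alpha^3-2\alpha\mu)$. Similarly, $S(G^*/e^*)=[f\Theta^*]$, where $\Theta^*$ arises by exchanging $(\alpha,\mu)$ and $(\beta,\nu)$. Now
	\[
		\Theta-\Theta^*=(\alpha-\beta)(\mu-\nu)^2+(\alpha^2-\beta^2)(\alpha\nu+\beta\mu)=\Omega\,(\alpha-\beta)\,,
	\]
	which proves~\eqref{eq:flip}.

	If $e$ is contractible, then $G/e$ is a triangulation. Otherwise $e$ lies in a non-facial triangle, and we claim that $S(G/e)=\sigma(G/e)=0$. Let $k\ge1$ be the number of vertices strictly on the side of this triangle that does not contain the outer face. They meet $3k$ edges of $G$, hence only $3k-1$ edges of $G/e$, and none of them is marked. This gives $S(G/e)=0$. Furthermore, apart from multiple edges, $G/e$ consists of two graphs $H_1,H_2$ glued along one edge, and each of them contains a triangle. So $P_{G/e}=P_{H_1}P_{H_2}/(q(q-1))$ has a multiple root at $q=2$, and $\sigma(G/e)=0$. The same applies to $G^*/e^*$.

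	We finish by induction, first on $n$ and then on the smallest degree of an inner vertex. For the triangle, $S=\sigma=1$. Let $v$ be an inner vertex of smallest degree. If this degree is three, then $S(G)=S(G-v)$ and $P_G=(q-3)P_{G-v}$. As $P_{G-v}(2)=0$, also $\sigma(G)=\sigma(G-v)$. Otherwise, let $w_1,w_2,w_3,w_4$ be consecutive neighbors of $v$. By planarity, $w_1w_3$ and $w_2w_4$ are not both edges. So we can flip $vw_2$ or $vw_3$, which lowers the degree of $v$. Then $S$ and $\sigma$ agree on $G^*$, $G/e$ and $G^*/e^*$, and by~\eqref{eq:flip} they agree on~$G$.
\end{proof}

\section{The Degree of the Volume Polynomial}\label{sec:volume}

We show in this section that the volume tells the realizations of a generic labeling apart. Orient the faces of $G$ coherently. The \emph{volume} of a placement is
\[
	\vol(\rho)=\frac16\sum_{uvw}\det\bigl(\rho(u),\rho(v),\rho(w)\bigr)\,,
\]
where the sum runs over the oriented faces. It is invariant under direct isometries. If $yz$ is contractible, then its restriction to $\{\rho(y)=\rho(z)\}$ is the volume for $G/yz$.

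The proof shrinks one edge to length zero. We first need a lemma saying that the volume changes to first order when this edge is opened again.

\begin{lem}\label{lem:slit}
	Let $uv$ be a contractible edge of $G$. At a generic point of $\{\rho(u)=\rho(v)\}$, the $3n-6$ forms $d\vol$ and $d\ell_e$, $e\in E_G\setminus\{uv\}$, are linearly independent on $(\CC^3)^{V_G}$. Hence their common kernel consists of the infinitesimal isometries.
\end{lem}
\begin{proof}
	It suffices to find one such point. Let $w,w'$ be the common neighbors of $u$ and~$v$. We use induction on $n$.

	Let $n=4$, and place $uww'$ as a nondegenerate triangle. Modulo infinitesimal isometries, a vector $\dot\rho$ in the common kernel vanishes at $u,w,w'$. Then $\dot\rho(v)$ is orthogonal to $\rho(w)-\rho(v)$ and $\rho(w')-\rho(v)$ because of the lengths, and to their cross product because of the volume. So $\dot\rho(v)=0$.

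	Let $n\ge5$, and take a vertex $y\notin\{u,v,w,w'\}$. It is adjacent to at most one of $u$ and $v$. By Lemma~\ref{lem:contractible}, it lies on a contractible edge of $G/uv$, which is the image of a unique edge $yz$ of $G$. The common neighbors of $y$ and $z$ in $G$ map injectively to common neighbors in $G/uv$. So there are exactly two of them, say $y_1$ and $y_2$, and $yz$ is contractible in $G$. The graph $(G/yz)/uv=(G/uv)/yz$ is a triangulation, so it has three edges fewer than $G/yz$. Thus $uv$ is contractible in $G/yz$, and the induction hypothesis applies.

	The vertices $z,y_1,y_2$ are neighbors of $y$, so they do not include both $u$ and $v$. Hence they are not collinear at a generic point with $\rho(u)=\rho(v)$. Lemma~\ref{lem:split}, applied to $H=G-uv$ and the function $\vol$, gives the required placement.
\end{proof}

\begin{thm}\label{thm:volume}
	The $N(G)$ inequivalent realizations of a generic labeling have pairwise distinct volumes.
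\end{thm}
\begin{proof}
	Call a placement \emph{separated} if its labeling has no induced zero-sum cycle, facial or not, if it is simple, and if no inequivalent realization of its labeling has the same volume. The separated placements form a constructible set that is closed under equivalence.

	This set is also open in the Euclidean topology. The first two conditions are open. Suppose that $\rho_j$ tends to a separated placement $\rho$, and that $\rho_j'\ne\rho_j$ has the same lengths, outer triangle and volume as $\rho_j$. A subsequence of the $\rho_j'$ converges in $Q^{V_G}$. Its limit is finite by Lemma~\ref{lem:infinity}, so it equals $\rho$. This contradicts the fact that $\rho$ is simple.

	A nonempty open constructible set has a complement of smaller dimension. By~$(*)$, it is therefore enough to find one separated placement. We use induction on $n$. A tetrahedron has two realizations, with opposite nonzero volumes.

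	Let $n\ge5$. Choose a contractible edge $uv$, with common neighbors $w,w'$, and an outer face not containing $v$. Let $\lambda'$ be a generic labeling of $G'=G/uv$. By Corollary~\ref{cor:generic}, the induction hypothesis and $(*)$, we may assume the following about its realizations: they are simple, their volumes are distinct, the triangle $uww'$ is nondegenerate in each of them, and each of them satisfies the conclusion of Lemma~\ref{lem:slit}. Define a labeling $\lambda_t$ of $G$ by $\lambda_t(uv)=t$, giving every other edge the label of its image in $G'$.

	\emph{No solution is lost at $t=0$.} Let $E_0=\{uv,uw,vw,uw',vw'\}$. The label of an edge outside $E_0$ is generic and appears on no other edge. So for small $t$, including $t=0$, all zero-sum cycles lie in $E_0$. The faces other than $uvw$ and $uvw'$ form a disk. It contains the outer face and all vertices, and its faces are connected to each other across edges outside $E_0$. By Lemma~\ref{lem:infinity}, every solution for $\lambda_0$ in $Q^{n-3}$ is finite. Hence there are finitely many of them, and by compactness all solutions for $\lambda_t$ are close to them when $t$ is small. For small $t\ne0$, the two faces in $E_0$ are not zero-sum, and the cycle $uwvw'$ is not induced. So $\lambda_t$ then has no induced zero-sum cycle.

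	We distinguish two kinds of solutions for $\lambda_0$.

	\emph{Solutions with $\rho(u)\ne\rho(v)$.} They lie in the set
	\[
		Y=\{\rho\colon\rho(u)\ne\rho(v),\ \ \ell_{uv}=\ell_{uw}-\ell_{vw}=\ell_{uw'}-\ell_{vw'}=0\}\,.
	\]
	The three defining functions have independent differentials on $Y$, as one sees from the derivatives with respect to $\rho(w)$, $\rho(w')$ and $\rho(u)$. So $Y$ is smooth. The edges other than $uv,vw,vw'$ correspond bijectively to the edges of $G'$, and their squared lengths define a map $Y\to\CC^{E_{G'}}$. By Sard's theorem, we may assume that $\lambda'^2$ is a regular value. Then all $d\ell_e$, $e\in E_G$, are independent at each solution of this kind, so the solution is simple. Near it, there is exactly one solution for $\lambda_t$. This solution, and hence its volume, is a holomorphic function of $t^2$.

	\emph{Solutions with $\rho(u)=\rho(v)$.} These are the solutions $\rho'$ for $\lambda'$. For $t\neq0$, substitute $\rho(v)=\rho(u)+t\delta$. The equations of $uv,vw,vw'$ become
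	\begin{equation}\label{eq:delta}
		\delta^2=1\,,\qquad 2\,\delta\cdot(\rho(w)-\rho(u))=t\,,\qquad 2\,\delta\cdot(\rho(w')-\rho(u))=t\,.
	\end{equation}
	The new system makes sense at $t=0$. There, the other equations do not involve $\delta$ and form the system~\eqref{eq:system} for $G'$. Since $uww'$ is nondegenerate in $\rho'$, the equations~\eqref{eq:delta} have two simple solutions $\pm\delta_0$ at $(\rho',0)$, and all their solutions for nearby $(\rho,t)$ are close to $\pm\delta_0$. The Jacobian of the new system at $(\rho',\pm\delta_0)$ is block triangular and invertible. The system is also invariant under $(t,\delta)\mapsto(-t,-\delta)$. Hence there is a holomorphic family of placements $\rho^t$, with $\rho^0=\rho'$, such that for small $t\ne0$ the solutions for $\lambda_t$ near $\rho'$ are exactly $\rho^t$ and $\rho^{-t}$. Both are simple.

	Write $\vol(\rho^t)=\vol(\rho')+\gamma t+O(t^2)$. The derivative $\dot\rho$ of $\rho^t$ at $t=0$ is annihilated by $d\ell_e$ for all $e\ne uv$. It satisfies $\dot\rho(v)-\dot\rho(u)=\pm\delta_0\ne0$, so it is not an infinitesimal isometry. Lemma~\ref{lem:slit} gives $\gamma\ne0$.

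	Now fix one $\rho'$ and compare $\vol(\rho^t)$ with the volumes of all other solutions for $\lambda_t$, as holomorphic functions of $t$. It differs from $\vol(\rho^{-t})$ because $\gamma\ne0$. It differs from the volumes coming from the other realizations of $\lambda'$, because the values at $t=0$ differ. It differs from the volumes coming from solutions of the first kind, because these are even in $t$. So $\rho^t$ is separated for all small $t\neq0$.
\end{proof}

Sabitov's theorem~\cite{Sabitov} states that there is a polynomial $\Psi\bigl((\ell_e)_{e\in E_G},X\bigr)$, monic in $X$, which vanishes at $X=\vol(\rho)$ for all real placements $\rho$. We can now give its least possible degree.

\begin{cor}\label{cor:sabitov}
	The polynomial relations between the squared edge lengths and the volume of real polyhedra of type $G$ are the multiples of one irreducible polynomial $\Phi_G$. It can be chosen monic in the volume, and its degree in the volume is $2^{n-4}|P_G'(2)|$.
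\end{cor}
\begin{proof}
	Real placements are Zariski dense, so the relations are those of the image of the map $\rho\mapsto((\ell_e)_e,\vol)$ on complex placements. The closure of this image is irreducible. By Theorem~\ref{thm:volume}, its projection to $\CC^{E_G}$ has generic fibers with exactly $N(G)$ points. So it is a hypersurface, and its irreducible equation $\Phi_G$ has degree $N(G)$ in the volume. Since $\Phi_G$ divides $\Psi$, its leading coefficient is constant.
\end{proof}

\section{Some Families of Triangulations}\label{sec:examples}

We evaluate $N(G)$ in several cases. Each value is both the generic number of realizations and the degree of $\Phi_G$.

\begin{exmp}
	If $G$ is obtained by gluing $G_1$ and $G_2$ along a face, then $P_G=P_{G_1}P_{G_2}/(q(q-1)(q-2))$, and hence $N(G)=N(G_1)N(G_2)$. In particular, a stacked triangulation has $N(G)=2^{n-3}$.
\end{exmp}

\begin{exmp}
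	Let $G$ be the bipyramid over a $k$-gon. Distinguishing whether the two apices have the same color, we find
	\[
		P_G=q\bigl((q-2)^k+(-1)^k(q-2)\bigr)+q(q-1)\bigl((q-3)^k+(-1)^k(q-3)\bigr)\,.
	\]
	Thus $|P_G'(2)|=2(k-2)$ and $N(G)=2^{k-1}(k-2)$. For $k=4$ we recover the degree $16$ of~\cite{AS}.
\end{exmp}

\begin{exmp}
	The chromatic polynomial of the icosahedron is $q(q-1)(q-2)(q-3)$ times
	\[
		q^8-24q^7+260q^6-1670q^5+6999q^4-19698q^3+36408q^2-40240q+20170\,.
	\]
	The last factor has the value $106$ at $q=2$. So $N(G)=2^9\cdot106=54272$, which agrees with the number of realizations found by computer; see~\cite{BES}.
\end{exmp}

Felsner and Zickfeld~\cite{FZ} proved that a triangulation has at most $3.56^n$ Schnyder woods, and that there are arbitrarily large triangulations with at least $2.37^n$. The first bound was already applied to realizations in~\cite{BES}. The second can now be applied too.

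\begin{cor}
	There are arbitrarily large triangulations with $N(G)\ge\frac18\cdot4.74^n$.
\end{cor}

For comparison, the gluing constructions in~\cite{GKT} give growth of order about $3.07^n$, even among all minimally rigid graphs in three-space.

\section{Conclusion}

For every triangulated sphere, we have determined the number of complex realizations with generic edge lengths and the degree of the volume polynomial. We have also shown that the nondegenerate labelings with fewer isolated realizations form an explicit union of hyperplanes, given by the induced cycles and their choices of signs.

Two natural problems are not settled by these results. The first concerns real polyhedra, for which $N(G)$ is only an upper bound on the number of isolated realizations. Is there, for every $G$, a labeling whose $N(G)$ realizations are all real? This is known for the octahedron and the pentagonal bipyramid~\cite{BELT}. The second concerns flexibility. Every nondegenerate flexible labeling lies on one of the hyperplanes, but a labeling on a hyperplane may lose realizations without becoming flexible. Which further equations distinguish the flexible ones?

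\end{document}
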